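\documentclass[a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb, amsthm, mathrsfs}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{cons}[thm]{Construction}
\newtheorem{setup}[thm]{Setup}
\numberwithin{equation}{thm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\sA}{\mathscr A}
\newcommand{\sE}{\mathscr E}
\newcommand{\sF}{\mathscr F}
\newcommand{\sG}{\mathscr G}
\newcommand{\sK}{\mathscr K}
\newcommand{\sL}{\mathscr L}
\newcommand{\sM}{\mathscr M}
\newcommand{\sN}{\mathscr N}
\newcommand{\sO}{\mathscr O}
\newcommand{\sP}{\mathscr P}
\newcommand{\sQ}{\mathscr Q}
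\newcommand{\sT}{\mathscr T}
\newcommand{\sV}{\mathscr V}
\newcommand{\sX}{\mathscr X}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fh}{\mathfrak h}
\newcommand{\db}{\bar\partial}
\newcommand{\ctr}{\mathbin{\lrcorner}}
\newcommand{\wt}{\widetilde}
\newcommand{\sEnd}{\mathscr E\!nd}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ad}{ad}

\title[The uniruled Kodaira problem]{The Kodaira problem for uniruled K\"ahler spaces: the sharp dimension bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every uniruled compact K\"ahler fourfold with rational singularities admits an algebraic approximation. In each dimension $n\ge5$, we construct a Mori fibre space over an approximable base which has no bimeromorphic contraction, and none of whose K\"ahler models with rational singularities is approximable. Hence a theorem of Graf and Schwald, known for even $n\ge10$, holds if and only if $n\ge5$.
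\end{abstract}

\maketitle

\section{Introduction}

A compact complex space $X$ is \emph{approximable} if it admits an \emph{algebraic approximation}, that is, a flat deformation whose projective fibres accumulate at the central fibre. Compact K\"ahler manifolds are approximable in dimension two by Kodaira~\cite{Kod63} and in dimension three by Lin~\cite{Lin}. Voisin~\cite{Voi04} showed that this fails from dimension four on. Her four-dimensional examples have Kodaira dimension zero, which leaves the following question.

\begin{ques}[Uniruled Kodaira problem]\label{question}
In which dimensions is every uniruled compact K\"ahler space with mild singularities approximable?
\end{ques}

For spaces that are not uniruled, one can improve matters by changing the model. Hacon and Wang~\cite{HW26} have recently proved Peternell's conjecture that minimal models are approximable. The ``modified Kodaira conjecture'' of~\cite[\S6.2]{HP} predicts an approximable terminal model in the uniruled case as well. Voisin~\cite{Voi06} constructed uniruled manifolds of even dimension $n\ge10$ with no approximable \emph{smooth} model. Graf and Schwald~\cite{GS20} showed that these contract to non-approximable Mori fibre spaces which have an approximable base and cannot be contracted any further. They left open whether some other model, necessarily with non-rigid singularities, is approximable.

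We answer Question~\ref{question} and determine the exact range of the theorem of Graf and Schwald. The larger part of the paper is devoted to the positive result, in which no change of bimeromorphic model is needed.

\begin{thm}[Uniruled fourfolds are approximable]\label{mainA}
Let $X$ be a uniruled compact K\"ahler space with rational singularities. If $\dim X\le4$, or if the rational quotient of $X$ has dimension at most two, then $X$ admits an algebraic approximation.
\end{thm}

Both bounds are optimal, since the following examples have a three-dimensional rational quotient.

\begin{thm}[Non-approximable bimeromorphic classes]\label{mainB}
For every $n\ge5$, there is a uniruled compact K\"ahler space $X$ of dimension $n$ such that:
\begin{enumerate}
\item $X$ is simply connected, and its singularities are terminal quotient singularities.
\item Every bimeromorphic morphism from $X$ to a normal complex space is an isomorphism. So the first step of any $K_X$-MMP is a Mori fibration.
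\item $X$ has a Mori fibration whose base is approximable.
\item No compact K\"ahler space with rational singularities that is bimeromorphic to $X$ admits an algebraic approximation.
\end{enumerate}
\end{thm}

The main theorem of~\cite{GS20} asserts (1)--(3) and the non-approximability of $X$ itself, for even $n\ge10$. We conclude:

\begin{cor}[The sharp range]
The statement of \cite[Thm.~1.2]{GS20} holds in dimension $n$ if and only if $n\ge5$.
\end{cor}

Property (4) allows non-rigid singularities and deformations that smooth them. In particular, the modified Kodaira conjecture fails in every dimension $n\ge5$.

\subsection*{Earlier work}
Theorem~\ref{mainA} extends the work of Schrack~\cite{Schr} and Lin~\cite{Lin} on uniruled threefolds. Its proof uses the classification of non-algebraic threefolds, due essentially to Fujiki~\cite{Fuj83}, in the form given in~\cite{Lin}. Regluing a fibration by vertical flows goes back to Kodaira and was developed in~\cite{Cla,Lin18,Lin}; see also~\cite{HW26}. The new difficulty is that the fourfold may carry arbitrary degenerate fibres and blow-ups over the threefold, and all of them have to be deformed.

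Our examples modify a construction of Demailly, Eckl and Peternell~\cite{DEP}. They tried to rigidify a three-dimensional torus by line bundles, encoded in a fibre product of $\bP^1$-bundles, and found that their manifolds are always approximable. We add an automorphism of order three. As in~\cite{Voi04,Voi06}, the resulting obstruction is an endomorphism field that is incompatible with a polarization.

\subsection*{Open questions}
We do not know whether Theorem~\ref{mainB}(4) remains true for models with non-rational singularities. Such singularities are known to affect approximability~\cite{HW26,Jia26}. We also do not treat the singular models of Voisin's original example.

\section{Basic facts and definitions}

\subsection*{Complex spaces}
K\"ahler spaces are normal. A \emph{fibration} is a proper surjective morphism with connected fibres. We write $a(X)$ for the algebraic dimension. A \emph{Hodge class} is a rational class of type $(p,p)$. A Moishezon K\"ahler manifold is projective. The Douady space of a compact K\"ahler manifold has countably many irreducible components, and they are compact~\cite{Fuj78}.

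A dominant meromorphic map of compact spaces is \emph{Moishezon} if it is bimeromorphic to a projective morphism. For a morphism of manifolds, it suffices that some line bundle be ample on one smooth fibre. Moishezon maps are stable under composition and under quotients by finite groups. By Hironaka's Chow lemma~\cite{Hir75}, the source of a Moishezon map has a smooth modification that is projective over the target. This modification can be chosen equivariantly for a finite group.

\subsection*{Deformation theory}
We use the following result of Koll\'ar--Mori~\cite[Prop.~11.4]{KM92} and Ran~\cite{Ran91}.

\begin{thm}[Blowing down deformations]\label{blowdown}
Let $f\colon X\to Y$ be a morphism of compact complex spaces with $f_*\sO_X=\sO_Y$ and $R^1f_*\sO_X=0$. Then $f$ extends to a morphism from any given deformation of $X$ to some deformation of $Y$.
\end{thm}

A \emph{Galois model} of a compact K\"ahler manifold $X$ is a compact K\"ahler manifold $\wt X$ with an action of a finite group $G$ and a bimeromorphic morphism $\wt X/G\to X$.

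\begin{lem}[Reductions]\label{reductions}
Let $X$ be a compact K\"ahler manifold.
\begin{enumerate}
\item If $X$ has arbitrarily small deformations that are approximable, then $X$ is approximable.
\item An equivariant deformation $(\wt X_t)$ of a Galois model induces a deformation $(X_t)$ of $X$, with $X_t$ bimeromorphic to $\wt X_t/G$.
\item A compact K\"ahler space with rational singularities is approximable if one of its resolutions is.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) holds because the Kuranishi family is complete at all nearby points. For (2) and (3), apply Theorem~\ref{blowdown}; the deformed morphisms remain bimeromorphic. In (3), the nearby fibres are K\"ahler with rational singularities~\cite[Prop.~5]{Nam01}, so they are projective as soon as they are Moishezon~\cite[Thm.~1.6]{Nam02}.
\end{proof}

\subsection*{Twisting}
Let $g\colon X\to B$ be a proper morphism of manifolds and $T_{X/B}=\ker dg$. A \emph{twisting form} is a $\db$-closed $(0,1)$-form on $B$ with values in $g_*T_{X/B}$. Locally it is $\mu=\sum g^*\beta_j\otimes v_j$ with $v_j$ holomorphic and vertical, and
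\[ [\mu,\mu]=\sum g^*(\beta_j\wedge\beta_k)\otimes[v_j,v_k]. \]
So $\mu$ is integrable if $B$ is a curve or if the $v_j$ commute. Since $\mu\bar\mu=0$, it then defines a complex structure $X_\mu$ regardless of its size. The map $g$ stays holomorphic, with the same fibres. In the commuting case, $X_\mu$ is obtained by regluing $X$ with the flows of a corresponding \v Cech cocycle. Forms invariant under a finite group give equivariant deformations.

\subsection*{Hodge theory}
The next lemma is a variant of the criterion of Green and Buchdahl; see~\cite[Prop.~5.20]{Voi03} and~\cite{Buc06}.

\begin{lem}[Density criterion]\label{density}
Let $(X_t)$ be a deformation of a compact K\"ahler manifold over a smooth germ. Let $\sP\subset\sK$ be holomorphic subbundles of the bundle with fibres $H^2(X_t,\sO)$. Let $W\subset H^2(X_0,\Q)$ be a subspace with $\gamma^{0,2}_t\in\sK_t$ for all $\gamma\in W$ and all $t$. Let $\alpha\in W_\R$ be of type $(1,1)$ on $X_0$, and assume that $\mu\mapsto\mu\ctr\alpha$ maps the Kodaira--Spencer classes onto $\sK_0/\sP_0$. Then there are pairs $(t,\gamma)$ arbitrarily close to $(0,\alpha)$ with $\gamma\in W$ and $\gamma^{0,2}_t\in\sP_t$.
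\end{lem}

\begin{proof}
The map $(t,\gamma)\mapsto\gamma_t^{0,2}\in\sK_t/\sP_t$, defined for $\gamma\in W_\R$, vanishes at $(0,\alpha)$. By Griffiths' formula it is submersive in $t$ there. Apply the implicit function theorem.
\end{proof}

The following use of fibre integration is also known; compare~\cite{CH24,HW26}.

\begin{lem}[A criterion for Moishezon maps]\label{moishezon}
Let $g\colon X\to B$ be a fibration of compact K\"ahler manifolds. Assume that $\gamma\in H^2(X,\Q)$ is ample on a smooth fibre and that $\gamma^{0,2}\in g^*H^{0,2}(B)$. Then $g$ is Moishezon.
\end{lem}

\begin{proof}
Write $\gamma=\gamma_1+g^*\beta$ with $\gamma_1$ of type $(1,1)$. Let $d$ be the fibre dimension and $e=g_*(\gamma^d)\in\Q_{>0}$. Then $g_*(\gamma^{d+1})=g_*(\gamma_1^{d+1})+(d+1)e\beta$. Hence $\gamma-\frac1{(d+1)e}g^*g_*(\gamma^{d+1})$ is a Hodge class, and it is ample on the given fibre.
\end{proof}

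\section{Fibrations over curves}

In this section and the next, we prove two approximation theorems in arbitrary dimension. The case of fourfolds will be reduced to them.

\begin{thm}[Moishezon divisors]\label{curve}
A compact K\"ahler manifold that is covered by Moishezon divisors is approximable.
\end{thm}

Let $X$ be such a manifold, of dimension $n$ and not projective. By Campana~\cite{Cam81}, there is an almost holomorphic fibration whose very general fibres are the equivalence classes for connectedness by compact curves, and these fibres are Moishezon. Here its base must be a curve $C$. By Lemma~\ref{reductions} we may modify $X$, so we obtain fibrations
\[ f\colon X\xrightarrow{\ g\ }B\longrightarrow C, \]
where $g$ is the algebraic reduction, $B$ is smooth projective, and the very general fibre $F_c$ of $f$ is projective.

We begin with an almost-homogeneity statement in the spirit of Campana~\cite{Cam85} and Fujiki~\cite{Fuj83}.

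\begin{lem}[Vertical vector fields]\label{fields}
The evaluation map $f^*f_*T_{X/B}\to T_{X/B}$ is generically surjective.
\end{lem}

\begin{proof}
Uncountably many $F_c$ embed in $\bP^{2n}$. So the Douady space of $X\times\bP^{2n}$ has a compact component whose general point is the graph of an embedding $\varphi\colon F_c\to\bP^{2n}$, with $c$ varying. A general point of its universal family is a pair $(\varphi,x)$ with $x\in F_c$. Send it to the pointed subvariety
\[ m(\varphi,x)=\big((g,\varphi)(F_c),\,(g,\varphi)(x)\big) \]
of $B\times\bP^{2n}$. This is a meromorphic map onto a projective variety $M$ over $B$. Let $R\subset X\times_BM$ be the closure of the set of pairs $(x,m(\varphi,x))$.

The fibres $R_x$ define a meromorphic map from $X$ to a Chow variety of $M$. It factors through the algebraic reduction $g$. So $R$ is the main component of $X\times_BM$, and the general fibre of $R\to M$ is a whole fibre $X_b$ of $g$.

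If $m(\varphi,x)=m(\varphi',x')$, then $\varphi'^{-1}\circ\varphi$ is an automorphism of $F_c$ over $B$ taking $x$ to $x'$. Hence for general $b$, the group $\Aut(F_c/B)$ has an open orbit in $X_b$. This Lie group has countably many components, so its Lie algebra spans $T_{X_b}$ at a general point. Conclude by generic base change.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{curve}]
Let $K\subset H^2(X,\Q)$ be the kernel of restriction to a smooth fibre of $f$. The Hodge structure $I=H^2(X,\Q)/K$ is polarizable. Write $I=I_1\oplus I_2$, where $I_1$ is the space of Hodge classes, and let $W\subset H^2(X,\Q)$ be the preimage of $I_1$.

Let $\omega$ be a K\"ahler class, and lift its $I_1$-component to a $(1,1)$-class $\alpha\in W_\R$. On a smooth projective fibre, $I_2$ pairs to zero with all curves. So $\alpha$ and $\omega$ have the same degree on these curves, and $\alpha$ is an ample real class on the fibre. We also write $\alpha$ for a closed $(1,1)$-form in this class.

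A holomorphic form $\sigma\in K^{2,0}$ vanishes on the smooth fibres. In a local coordinate $u$ on $C$ we can thus write $\sigma=du\wedge\phi$, with $\phi$ a relative holomorphic $1$-form. Integrating first over the fibres, we see that
\begin{equation}\label{definite}
\int_X\sigma\wedge\bar\sigma\wedge\alpha^{n-2}\ne0\qquad\text{for }0\ne\sigma\in K^{2,0}.
\end{equation}
In particular, $\alpha^{n-2}$ defines a perfect pairing between $K^{2,0}$ and $K^{0,2}$.

Fix a small disc $D\subset C$ of regular values. Consider the twisting forms $\mu=\rho\,d\bar u\otimes v$, where $\rho\in C_c^\infty(D)$ and $v\in H^0(f^{-1}(D),T_{X/B})$. The classes $\mu\ctr\alpha$ lie in $K^{0,2}$. Put $P=K\cap g^*H^2(B,\Q)$. We claim that they span $K^{0,2}/P^{0,2}$.

Let $\sigma\in K^{2,0}$ be orthogonal to all of them and to $P^{0,2}$. As $\rho$ is arbitrary, we get for $u\in D$
\[ 0=(n-1)\int_{F_u}\phi\wedge\iota_v\alpha\wedge\alpha^{n-2}=\phi(v)\int_{F_u}\alpha^{n-1}. \]
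The second equality comes from contracting $\phi\wedge\alpha^{n-1}=0$ with $v$, the function $\phi(v)$ being constant on $F_u$. Thus $\iota_v\sigma=0$. By Lemma~\ref{fields}, $\sigma$ is annihilated by $T_{X/B}$. Being closed, it descends to the set of regular values of $g$. The descended form extends to $B$, as a multiple of $g_*(\sigma\wedge\omega^{n-\dim B})$. So $\sigma\in P^{2,0}$, and $\sigma=0$ by~\eqref{definite}. This proves the claim.

Twist by a finite-dimensional space of such forms that still spans. The map $g$ stays holomorphic and the fibres of $f$ are unchanged. So $K$ and $P$ remain Hodge substructures, and $\gamma_t^{0,2}\in K_t^{0,2}$ for $\gamma\in W$. Lemma~\ref{density} yields arbitrarily small $t$ and $\gamma\in W$ near $\alpha$ with $\gamma_t^{0,2}\in g^*H^{0,2}(B)$. Such a $\gamma$ is ample on a fixed very general fibre of $f$, hence on a smooth fibre of $g$. By Lemma~\ref{moishezon}, $X_t$ is Moishezon and therefore projective.
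\end{proof}

\section{Moishezon maps to surfaces}

\begin{thm}[Two-dimensional bases]\label{surface}
A compact K\"ahler manifold with a Moishezon map onto a space of dimension at most two is approximable.
\end{thm}

For $\bP^1$-fibrations this is due to Lin~\cite{Lin}, who uses semiregularity of twisted vector bundles when the base has algebraic dimension zero. We replace the trace map by the characters of a minimal structure group. We also work with compact supports, so that the degenerate fibres need not be analyzed.

If the base $S$ is Moishezon, there is nothing to prove. If it is a surface with $a(S)=1$, Theorem~\ref{curve} applies. After a modification, we may thus assume that $g\colon X\to S$ is projective and that $S$ is a torus or a K3 surface with $a(S)=0$. Then $\NS(S)$ is negative definite, and the finitely many curves on $S$ are contracted by a map $S\to\bar S$ to a normal surface without curves.

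Call $S^\circ\subset S$ \emph{big} if it is the complement in $\bar S$ of a finite set containing the singular points. Let $N$ be $g$-very ample and $\sF=g_*N$, of rank $r$. Over a big open set, $g$ is smooth and $\sF$ is locally free.

\subsection{The minimal structure group}

\begin{lem}[Equivariant maps]\label{orbit}
Let $P$ be a holomorphic reduction of the frame bundle of $\sF|_{S^\circ}$ to an algebraic subgroup $H\subset\GL_r$. Let $V$ be an algebraic representation of $H$.
\begin{enumerate}
\item The associated bundle $P\times^HV$ extends to a coherent sheaf on $\bar S$.
\item Over a smaller big open set, any given equivariant holomorphic map $P\to\bP(V)$ or $P\to V$ takes values in a single orbit.
\end{enumerate}
\end{lem}

\begin{proof}
By Levi's theorem, meromorphic functions on $S^\circ$ extend to $\bar S$, also locally. Applied to Pl\"ucker coordinates, this shows that subbundles and quotient bundles of an extendable bundle extend. Since $V$ is a subquotient of a sum of tensor representations of $\GL_r$, we get~(1).

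For (2), it suffices to treat $\bP(V)$. Let $Q$ be the Zariski closure of the image. The group $H$ permutes its components transitively. An invariant rational function on $Q$ gives a meromorphic function on $S$, and so it is constant. By Rosenlicht's theorem, $Q$ has a dense open orbit. The complement is cut out by a subrepresentation of homogeneous polynomials. The locus in $S^\circ$ where our map leaves the orbit is therefore the zero set of a non-zero section of an extendable bundle. Its closure in $\bar S$ is a proper analytic subset, hence finite.
\end{proof}

A frame of $\sF$ at $s$ embeds $X_s$ in $\bP^{r-1}$. Apply Lemma~\ref{orbit} to the resulting map from the frame bundle to the Hilbert scheme. We obtain a reduction $P$ to an algebraic group $H$ preserving a subvariety $F\subset\bP^{r-1}$, with
\[ (X,N)|_{S^\circ}=P\times^H(F,\sO_F(1)). \]
Among all such reductions over big open sets, fix one with $H$ minimal. Let $\fh$ be the Lie algebra of $H$. Let $A$ be a connection on $P$ compatible with the holomorphic structure, with curvature $\Theta(A)$.

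\begin{lem}[Sections of the coadjoint bundle]\label{coadjoint}
Every $\lambda\in H^0(S^\circ,(\ad P)^\vee)$ is given by an $H$-invariant element of $\fh^\vee$. The class of $\lambda(\Theta(A))$ in $H^2(S^\circ,\C)$ comes from $\NS(S)\otimes\C$.
\end{lem}

\begin{proof}
By Lemma~\ref{orbit}, over a smaller big open set $\lambda\colon P\to\fh^\vee$ takes values in one orbit. This reduces $P$ to the stabilizer of a point. By minimality the orbit is a point.

An invariant functional factors through the Lie algebra of $H/[H,H]$. So it is a linear combination of differentials of homomorphisms $H\to\mathbb G_m$ and $H\to\mathbb G_a$. The first kind gives the curvature of a line bundle, which extends to $S$ by Lemma~\ref{orbit}. The second kind gives an exact form, because a $\mathbb G_a$-torsor has a smooth section.
\end{proof}

\subsection{Proof of Theorem~\ref{surface}}

Let $\sigma$ be the symplectic form of $S$. If a bundle $\sG$ on $S^\circ$ has a coherent extension $\bar\sG$, then $H^2_c(S^\circ,\sG)=H^2(\bar S,\bar\sG)$. Serre duality therefore gives:

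\medskip\noindent$(*)$\quad A compactly supported $\sG$-valued $4$-form on $S^\circ$ equals $\db a\wedge\sigma$ for a compactly supported $(0,1)$-form $a$ if and only if it pairs to zero with $H^0(S^\circ,\sG^\vee)$.

\medskip\noindent\emph{Step 1: Deforming $S$.}
Let $\omega$ be a K\"ahler class on $S$ and $\omega'$ its orthogonal projection to $\NS(S)^\perp$. Then $\omega\cdot\omega'\ge\omega^2>0$. The classes $\omega'$ and $[\bar\sigma]$ vanish on all curves. So they are represented by closed forms $\tau_1,\tau_2$ with compact support in $S^\circ$. We construct a formal series
\[ \sigma_t=\sigma+\sum_{k\ge1}t^k\sigma_k,\qquad \sigma_1=\tau_1+db_1,\qquad \sigma_k=c_k\tau_2+db_k\quad(k\ge2), \]
with $b_k$ compactly supported in $S^\circ$ and $\sigma_t^2=0$. In order $k$ the equation is
\[ 2\sigma\wedge\sigma_k=-\sum_{0<i<k}\sigma_i\wedge\sigma_{k-i}. \]
By $(*)$ with $\sG=\sO$, we can solve for $b_k$ once both sides have the same integral. For $k=1$ this holds since $\omega'$ has type $(1,1)$. For $k\ge2$ it determines $c_k$. Note that every $[\sigma_k]$ is orthogonal to $\NS(S)$.

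\medskip\noindent\emph{Step 2: Deforming $P$.}
We construct $A_t=A+\sum_{k\ge1}t^ka_k$, with $a_k$ compactly supported in $S^\circ$, such that $\Theta(A_t)\wedge\sigma_t=0$. Suppose that $a=\sum_{i<k}t^ia_i$ solves this modulo $t^k$. Let $R_k$ be the coefficient of $t^k$ in $\Theta(A+a)\wedge\sigma_t$. It has compact support, and we must solve $\db a_k\wedge\sigma=-R_k$.

Let $\lambda$ be as in Lemma~\ref{coadjoint}. Since it kills commutators,
\[ \lambda(\Theta(A+a))=\lambda(\Theta(A))+d\lambda(a). \]
By Stokes' theorem and Lemma~\ref{coadjoint}, we get $\int\lambda(R_k)=\int\lambda(\Theta(A))\wedge\sigma_k=0$. So $a_k$ exists by $(*)$.

\medskip\noindent\emph{Step 3: Convergence and projectivity.}
The kernel of $\sigma_t$ is a formal involutive deformation of $T^{0,1}_S$. The equation of Step~2 says that $\Theta(A_t)$ vanishes on this kernel. So we have a formal deformation of the holomorphic bundle $P\to S^\circ$, and hence of $(X,N)|_{S^\circ}$. In each order the change of the $\db$-operators is supported over a compact subset of $S^\circ$. Extending by zero, we get a formal deformation of $g\colon X\to S$ and of $N$. Its Kodaira--Spencer class $\mu\in H^1(X,T_X)$ satisfies $\mu\ctr g^*\omega\ne0$, because $\int_S\omega\wedge\sigma_1\ne0$.

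On the Kuranishi space of $X$, the groups $H^2(X_t,\sO)$ form a vector bundle compatible with base change~\cite[Thm.~5.5]{Del68}. Consider the closed analytic subspace on which $c_1(N)$ maps to zero in this bundle and the map from $g^*H^2(S,\C)$ has rank at most one. Our formal arc lies in this subspace, since along it the latter map factors through $H^2(S_t,\sO)$. By Artin approximation~\cite{Art68}, the subspace contains a convergent arc with Kodaira--Spencer class $\mu$.

Along this arc, $W=g^*H^2(S,\Q)+\Q c_1(N)$ spans a line subbundle $\sK$. Apply Lemma~\ref{density} with $\sP=0$ and the K\"ahler class $\alpha=c_1(N)+mg^*\omega$, where $m\gg0$. We find arbitrarily small $t$ such that $X_t$ has a rational K\"ahler class. \qed

\section{Fibrations over simple tori and torus bundles}

The aim of this section and the next is to deform certain fourfolds into the range of Theorems~\ref{curve} and~\ref{surface}.

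\begin{dfn}[Tractable pairs]
Let a finite group $G$ act on a compact K\"ahler manifold $X$. The pair $(X,G)$ is \emph{tractable} if there are arbitrarily small equivariant deformations $X_t$, possibly trivial, such that $X_t/G$ is covered by Moishezon divisors or has a Moishezon map onto a surface.
\end{dfn}

By Lemma~\ref{reductions} and the two theorems, \emph{a manifold with a tractable Galois model is approximable.}

\subsection{Simple tori}

A torus is \emph{simple} if it has no subtori other than $0$ and itself. In a simple non-projective torus, all proper analytic subsets are finite~\cite[\S10]{Uen75}. For a sheaf $\sG$ of rank $r$, put $\Delta(\sG)=2rc_2(\sG)-(r-1)c_1(\sG)^2$.

Bando and Siu~\cite[Cor.~3]{BS94} proved that an $\omega$-stable reflexive sheaf on a compact K\"ahler $m$-fold has $\Delta\cdot\omega^{m-2}\ge0$, with equality only if it is a projectively flat Hermitian bundle. We apply this to tori, as Voisin did in~\cite{Voi02}.

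\begin{lem}[Sheaves on simple tori]\label{bogomolov}
Let $T$ be a simple non-projective torus of dimension two or three.
\begin{enumerate}
\item If $\dim T=3$, a torsion-free sheaf $\sG$ without subsheaves of intermediate rank has $\Delta(\sG)=0$.
\item Let $\pi\colon F\to T$ be a fibration from a manifold, with general fibre $\bP^1$, and $\sA=(\pi_*T_{F/T})^{\vee\vee}$. If $\dim T=2$, assume that $c_2(\sA)=0$. Then $\pi$ has a meromorphic section after base change by multiplication by $2$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We may assume that $\sG$ is reflexive. It is stable for every K\"ahler class $\omega$, so $\Delta(\sG)\cdot\omega\ge0$ for all $\omega$. Under $H^4(T,\Q)\cong H^2(T^\vee,\Q)$, the class $\Delta(\sG)$ thus becomes a semipositive Hodge class on the dual torus. Its kernel defines a subtorus. As $T^\vee$ is simple and not projective, the class is zero.

(2) The sheaf $\sA$ has rank three and is self-dual by the Killing form. If it had no subsheaf of rank one, it would have none of rank two either. It would then be stable with $c_1=c_2=0$, hence unitary flat. But $\pi_1(T)$ is abelian, so it would split.

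So $\sA$ has a subsheaf of rank one. The zeros of the corresponding vector fields form a multisection of degree at most two. It is \'etale outside a finite subset of $T$, so it splits after the base change.
\end{proof}

\begin{prp}[Simple three-dimensional tori]\label{threetorus}
Let $X$ be a compact K\"ahler fourfold and $\pi\colon X\to T$ a $G$-equivariant fibration with general fibre $\bP^1$ onto a simple non-projective torus. Then $(X,G)$ is tractable.
\end{prp}

\begin{proof}
Pull back by multiplication by $2$, and replace $G$ by the group of all lifts of its elements. Over the complement $T^\circ$ of a finite $G$-stable set, $\pi$ is now a $\bP^1$-bundle with a section. The complement of the section is a torsor under its conormal bundle $L$. As the section is meromorphic, $L$ extends to a line bundle on $T$. Since $\dim T=3$, we have $H^1(T^\circ,L)=H^1(T,L)$. So $X|_{T^\circ}$ extends to the bundle $X'\to T$ of lines in an extension
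\begin{equation}\label{extension}
0\to L\to\sV\to\sO_T\to0.
\end{equation}
By Hartogs' theorem $G$ acts on $X'$. The class $\ell=c_1(L)$ is zero or non-degenerate, because $T$ is simple.

\medskip\noindent\emph{Step 1: The group.}
The division algebra $\End(T)\otimes\Q$ has dimension dividing $6$, so it is a field. The linear parts of $G$ are thus the powers of a root of unity $\zeta$. If $\zeta$ had degree $6$, then $T$ would have complex multiplication by a CM field and would be projective. So $\zeta$ has degree at most two.

Suppose that $\ell\ne0$ and that $h\in G$ moves the section. The two sections are disjoint, as $T$ has no divisors. Their normal bundles are then inverse to each other, so $h^*\ell=-\ell$. This forces the linear part of $h$ to have order four, and $\ell$ to be a sum of alternating forms on its two eigenspaces in $H_1(T,\C)$. These have dimension three, so $\ell$ is degenerate, a contradiction. Thus $\ell$ is always invariant, and \eqref{extension} is equivariant if $\ell\neq0$.

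\medskip\noindent\emph{Step 2: Deforming $T$.}
Choose coordinates in which $\zeta$ is diagonal and $\ell=i\sum\lambda_j\,dz_j\wedge d\bar z_j$. Let $\omega=i\sum w_j\,dz_j\wedge d\bar z_j$ with $w_j>0$. If $\ell\ne0$, we take the ratios $\lambda_j/w_j$ to be distinct. For $\mu=\sum\mu_{jk}\,d\bar z_j\otimes\partial_k$, the forms $\mu\ctr\ell$ and $\mu\ctr\omega$ have coefficients
\[ \lambda_k\mu_{jk}-\lambda_j\mu_{kj}\qquad\text{and}\qquad w_k\mu_{jk}-w_j\mu_{kj}, \]
up to a constant. So contraction with $\omega$ maps $\{\mu\mid\mu\ctr\ell=0\}$ onto $H^{0,2}(T)$. It therefore maps the invariant part $V$ of this space onto $H^{0,2}(T)^G$. The tori $T_\mu$ with $\mu\in V$ small form an equivariant deformation along which $\ell$ stays of type $(1,1)$. By Lemma~\ref{density} with $W=H^2(T,\Q)^G$, it is an algebraic approximation.

\medskip\noindent\emph{Step 3: Deforming $X$.}
If $\ell\ne0$, the invariant connection on $L$ with constant curvature makes $L$ a holomorphic family of linearized line bundles $L_\mu$. A non-degenerate line bundle has a single non-zero cohomology group, so $h^1(L_\mu)$ is constant. The invariant class of~\eqref{extension} thus extends, and $X'$ deforms equivariantly over $(T_\mu)$.

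If $\ell=0$, then $\sV$ is $\sO\oplus L$ or a self-extension of $\sO$. It has a flat connection for which all its endomorphisms are parallel. So the centre of $H^0(X',T_{X'})$ maps onto the Lie algebra of $T$. An equivariant linear section lifts each $\mu\in V$ to an invariant integrable form on $X'$. Again $X'$ deforms equivariantly over $(T_\mu)$.

Finite group actions can be linearized in families. Hence the family $X'_\mu\to T_\mu$ is equivariantly trivial over a neighbourhood $U$ of $T\setminus T^\circ$. Replace the constant family $X'|_U$ by the constant family $X|_U$. This gives an equivariant deformation of $X$ with $X_\mu$ bimeromorphic to $X'_\mu$. It is Moishezon whenever $T_\mu$ is projective.
\end{proof}

\subsection{Principal torus bundles}

Let $T=\ft/\Lambda$ be a torus and $p\colon Y\to B$ a principal $T$-bundle of compact K\"ahler manifolds, with class $\eta\in H^1(B,\sO_B(T))$. By Blanchard~\cite{Bla56}, the Leray spectral sequence of $p$ degenerates over $\Q$ and the image of $\eta$ in $H^2(B,\Lambda)$ is torsion. So $\eta$ determines an element
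\[ \eta_0\in H^1(B,\sO)\otimes\ft \]
up to \emph{rational} elements, that is, up to the image of $H^1(B,\Lambda_\Q)$. The class $\eta$ is torsion if and only if $\eta_0$ is rational. Rational elements are dense, since $H^1(B,\Lambda_\R)\to H^1(B,\sO)\otimes\ft$ is surjective. With a suitable sign convention, twisting $Y$ by a form of class $t$ replaces $\eta_0$ by $\eta_0+t$. If $p$ is $G$-equivariant, we can take $\eta_0$ invariant by averaging.

\begin{lem}[Split bundles]\label{split}
The following are equivalent.
\begin{enumerate}
\item $\eta$ is torsion.
\item $p$ has a multisection.
\item Some Hodge class of degree $2\dim T$ on $Y$ is non-zero on the fibres.
\item Some morphism from $Y$ to a torus is an isogeny on the fibres.
\end{enumerate}
\end{lem}

\begin{proof}
If $m\eta=0$, then $Y/T[m]$ has a section, which gives (2). Clearly (2) implies (3). For $\gamma$ as in (3), the kernel of $p_*(\gamma\cup\cdot)\colon H^1(Y,\Q)\to H^1(B,\Q)$ is a Hodge substructure mapping isomorphically to $H^1(T,\Q)$. This gives (4). Under (4), the quotient of $Y$ by a finite subgroup of $T$ is a product, so (1) holds.
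\end{proof}

In this case we call $p$ \emph{split}. An irreducible curve in $B$ is \emph{split} if the pullback of $p$ to its normalization is.

\begin{prp}[Bundles of simple two-dimensional tori]\label{twotorus}
Assume that $B$ is a curve, $\dim T=2$ and $a(T)=0$. Let $X$ be a compact K\"ahler fourfold and $\pi\colon X\to Y$ a fibration with general fibre $\bP^1$. If $\pi$ and $p$ are $G$-equivariant, then $(X,G)$ is tractable.
\end{prp}

\begin{proof}
The map $\pi$ is Moishezon, since $-K_X$ is ample on its general fibre. Suppose first that $p$ is split. Then there is a morphism $q\colon Y\to T$ that is equivariant for multiplication by some $m>0$. It is unique up to translation, because $T$ contains no curves. So $G$ acts on the target of $q$. As $(p,q)$ is finite, $q$ is projective, and $X/G\to T/G$ is Moishezon.

Now suppose that $p$ is not split. No proper subvariety of $Y$ dominates $B$, so $X_b\to Y_b$ is a $\bP^1$-bundle for general $b$. By Lemma~\ref{split}, $c_2(\pi_*T_{X/Y})$ vanishes on $Y_b$. By Lemma~\ref{bogomolov}, after an isogeny $X_b$ is the projectivization of a bundle
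\[ 0\to L\to\sV\to\mathscr I_Z\to0 \]
with $Z$ finite. We have $0=\Delta(\sV)=4\operatorname{length}(Z)-c_1(L)^2$, and $\NS(T)$ is negative definite. So $Z=\emptyset$ and $c_1(L)=0$. Thus $\sV$ is flat, and all constant vector fields lift to its projectivization. Averaging over the kernel of the isogeny, we see that they lift to $X_b$. By base change, they lift to $X$ over a small disc $D\subset B$.

By Serre duality, every class in $H^1(B,\sO)$ has a representative supported in $D$. After averaging, every $t\in(H^1(B,\sO)\otimes\ft)^G$ therefore lifts to an invariant twisting form for $X\to B$, linearly in $t$. We obtain equivariant deformations $X_t\to Y_t$. There are arbitrarily small $t$ with $\eta_0+t$ rational, and for these the first case applies.
\end{proof}

\section{Fibrations over elliptic bundles}

\begin{setup}\label{setup}
Let $g\colon X\xrightarrow{\pi}Y\xrightarrow{p}B$ be $G$-equivariant surjective morphisms of compact K\"ahler manifolds. Here $B$ is a surface, $p$ is a principal bundle under an elliptic curve $E=\ft/\Lambda$, and $\pi$ is projective with general fibre a union of copies of $\bP^1$.

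If $a(B)=1$, we assume in addition that $\pi$ has connected fibres and that $Y$ is an equivariant principal bundle over a curve $C$ under a two-dimensional torus $A\supset E$ with $a(A)=1$, so that $B=Y/E$.
\end{setup}

\begin{thm}[Elliptic bundles]\label{elliptic}
In Setup~\ref{setup}, the pair $(X,G)$ is tractable.
\end{thm}

If $p$ is split, then $X/G\to B/G$ is Moishezon. So assume that $p$ is not split. Choose a $G$-linearized $\pi$-very ample line bundle $N$ and put $\sF=\pi_*N$. For $k\gg0$, the subspace $X\subset\bP(\sF)$ is cut out by the kernel of $\operatorname{Sym}^k\sF\to\pi_*N^k$. Let $z$ be a linear coordinate on $\ft$.

\subsection{Lifting the translations}

We show that, apart from finitely many points, translations can fail to lift only over split curves. These are the curves along which $Y$ need not be changed.

\begin{lem}[Semistability]\label{semistable}
There is a $G$-stable finite union $\Sigma\subset B$ of points and split curves with the following property. For $b\notin\Sigma$, the sheaves $\sF$ and $\pi_*N^k$ are locally free near $Y_b$ and semistable of degree zero on $Y_b$.
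\end{lem}

\begin{proof}
We treat $\sF$, the other sheaf being analogous. Let $\Gamma$ be $B$ or a non-split curve. It suffices to prove the assertion for $b$ in a dense Zariski open subset of $\Gamma$. No proper subvariety of $Y_\Gamma$ dominates $\Gamma$. The singular set of the torsion-free sheaf $\sF$ has dimension at most one, so it misses the general fibre over $\Gamma$.

Replace $\Gamma$ by its normalization. Every coherent sheaf on $Y_\Gamma$ is locally free along the general fibre, and has degree zero on it by Lemma~\ref{split}. Let $r$ be the rank of $\sF$ and $\sG=\sF^{\otimes(r+1)}|_{Y_\Gamma}$. On a general fibre $Y_b$, the image of $p^*p_*\sG\to\sG$ is a globally generated subbundle of degree zero, hence trivial. By base change it contains all sections of $\sG|_{Y_b}$. So non-zero sections have no zeros.

If $\sF|_{Y_b}$ had a subbundle of positive degree, its $(r+1)$st tensor power would have slope greater than one. By Riemann--Roch it would have a non-zero section with a zero, a contradiction.
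\end{proof}

For $b\notin\Sigma$, the \emph{spectrum} at $b$ is the finite subset of $\Pic^0(E)$ formed by the Jordan--H\"older factors of $\sEnd(\sF)|_{Y_b}$. The spectra are the fibres over $B\setminus\Sigma$ of a closed analytic subset of $B\times\Pic^0(E)$. Locally on $B$, this subset is the support of the first direct image of $\sEnd(\sF)$ twisted by the Poincar\'e bundle. We call the spectrum \emph{constant} if the union of all spectra is finite.

The next lemma is a relative version of the canonical flat connection on semistable bundles of degree zero; compare~\cite{Sim92}.

\begin{lem}[Lifting vector fields]\label{lift}
Locally over $B\setminus\Sigma$, the field $\partial_z$ lifts to a holomorphic vector field on $X$. If the spectrum is constant, there is a lift $v$ over all of $B\setminus\Sigma$ which $G$ transforms in the same way as $\partial_z$.
\end{lem}

\begin{proof}
Trivialize $Y$ as $E\times U$ near $b\notin\Sigma$. Consider bundles presented as
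\begin{equation}\label{normalform}
\bigoplus_iL_i\otimes\big(\C^{r_i},\ \db+M_i(u)\,d\bar z\big),
\end{equation}
where the $L_i$ are unitary flat line bundles on $E$ and the matrices $M_i(u)$ are holomorphic in $u\in U$ and nilpotent at $b$.

By~\cite{Ati57}, a semistable bundle of degree zero on $E$ has such a presentation with constant nilpotent $M_i$ and distinct $L_i$. Varying the $M_i$ gives a family with surjective Kodaira--Spencer map, which is therefore complete. After shrinking $U$, both $\sF$ and $\pi_*N^k$ thus have the form~\eqref{normalform}.

Differentiation along $\partial_z$ in the flat frames commutes with the $\db$-operator. It defines a holomorphic partial connection $\nabla$, compatible with tensor operations. For $u$ near $b$, every holomorphic section on $E\times\{u\}$ is killed by $\nabla$. Indeed, on a non-zero Fourier mode the $\db$-operator is $M_i(u)$ plus a scalar bounded away from zero, so it is invertible. Applying this to bundles of homomorphisms, we see that all homomorphisms commute with $\nabla$. In particular $\nabla$ preserves the equations of $X$, and the induced vector field on $\bP(\sF)$ is tangent to $X$.

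This field depends only on the connection on $\sEnd(\sF)$. If the spectrum is constant, the eigenvalues of the matrices presenting $\sEnd(\sF)$ vary continuously in a discrete set. So these matrices are nilpotent for all $u$. By the previous paragraph, a connection obtained from a nilpotent presentation on a fibre is independent of the presentation. It is compatible with isomorphisms covering automorphisms of the curve $E$, since these preserve the class of nilpotent presentations. The local lifts therefore glue, and they transform as claimed.
\end{proof}

\subsection{Proof of Theorem~\ref{elliptic}}

If the spectrum is not constant, then by~\eqref{normalform} some component of the spectral set dominates $B$ and has non-constant projection to $\Pic^0(E)$. In particular $a(B)\ge1$. So there are three cases.

\medskip\noindent\emph{Case 1: The spectrum is constant.}
Let $\Sigma^\nu$ be the normalization of the one-dimensional part of $\Sigma$. Consider the morphism of Hodge structures
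\[ \rho\colon H^1(B,\Lambda_\Q)\to H^1(\Sigma^\nu,\Lambda_\Q). \]
The restriction of $\eta_0$ to $\Sigma^\nu$ is rational, because the curves in $\Sigma$ are split. The target of $\rho$ is polarizable, so the image is a direct summand. Changing $\eta_0$ by a rational element and averaging, we can therefore assume that $\eta_0$ lies in
\[ V=\big(\ker(H^1(B,\sO)\to H^1(\Sigma^\nu,\sO))\otimes\ft\big)^G. \]
The image of $(\ker\rho)^G$ is dense in $V$. So $\eta_0+t$ is rational for arbitrarily small $t\in V$.

Write $t=[\bar\theta]\otimes\partial_z$, where $\theta$ is a holomorphic $1$-form with zero pullback to $\Sigma^\nu$. Its integrals over loops in $\Sigma$ vanish, so $\bar\theta$ is exact near $\Sigma$. Hence its Dolbeault class has a representative $\beta$ vanishing near $\Sigma$. With $v$ as in Lemma~\ref{lift}, the average of $g^*\beta\otimes v$ over $G$ is an integrable twisting form on all of $X$. We can choose it linearly in $t$.

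This gives equivariant deformations $X_t\to Y_t\to B$. The first map is Moishezon since $-K_{X_t}$ is ample on its general fibre. The second is Moishezon when $\eta_0+t$ is rational. So $(X,G)$ is tractable.

\medskip\noindent\emph{Case 2: The spectrum is not constant and $B$ is projective.}
We show that $B$ is covered by split curves, so that $X$ is covered by Moishezon divisors. Resolving a component of the spectral set, we get a projective surface $B'$, generically finite over $B$, and a non-constant map $s\colon B'\to\Pic^0(E)$. Let $p\colon Y'\to B'$ be the induced bundle and $\sG$ the pullback of $\sEnd(\sF)$.

Locally on $B'$, the map $s$ defines a line bundle $\sM$ on $Y'$, unique up to pullbacks from the base. The images of $\sM\otimes p^*p_*(\sM^{-1}\otimes\sG)\to\sG$ glue to a coherent sheaf. Its determinant $\sL$ restricts on the general fibre $Y'_b$ to a fixed positive multiple of $s(b)$.

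Put $M=H^2(Y',\Q)/p^*H^2(B',\Q)$ and $M_0=H^1(B',\Q)\otimes H^1(E,\Q)$. There is an exact sequence
\[ 0\to M_0\to M\to H^2(E,\Q)\to0. \]
Since $\sL$ has fibre degree zero, $u(\gamma)=p_*(\gamma\cup c_1(\sL))$ defines a morphism of Hodge structures $u\colon M\to H^2(B',\Q)$. The target is polarizable, so there is a projection onto $u(M_0)$. Let $M'$ be the kernel of the composite $M\to u(M_0)$. Then $M'+M_0=M$, so $M'$ contains a class of non-zero fibre degree.

Let $w$ be a linear coordinate on $\Pic^0(E)$. The image of $c_1(\sL)$ in $M_0$ is a non-zero multiple of $s^*dw\otimes d\bar z$ plus its conjugate. So for a holomorphic $1$-form $\phi$, the class $u(\phi\otimes dz)$ is a non-zero multiple of $\phi\wedge s^*dw$. Every element of $(M')^{2,0}$ is therefore of the form $\phi\otimes dz$ with $\phi\wedge s^*dw=0$.

Such a $\phi$ vanishes on each component $\Gamma$ of a general fibre of $s$. Thus the image of $M'$ in $H^2(Y'_\Gamma,\Q)/p^*H^2(\Gamma,\Q)$ is of type $(1,1)$, and so is its preimage in $H^2(Y'_\Gamma,\Q)$. By Lemma~\ref{split}, $\Gamma$ is split. Its image in $B$ is then split as well.

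\medskip\noindent\emph{Case 3: The spectrum is not constant and $a(B)=1$.}
Here we deform the torus $A$. Put $E'=A/E$ and let $h\colon B\to C$ be the projection. The only curves in $B$ are the fibres of $h$. They are not split, as $A$ is not projective. So $\Sigma$ is finite. All curves in $A$ are translates of $E$, so no proper subvariety of $Y$ dominates $C$. Hence $\pi$ is a $\bP^1$-bundle over the complement $C^\circ$ of a non-empty finite $G$-stable set containing $h(\Sigma)$.

\smallskip\emph{The general fibre.}
For $b$ over $C^\circ$, write $X_b=\bP(V_b)$. Then $\sF|_{Y_b}$ is a twist of a positive symmetric power of $V_b$, so $V_b$ is semistable. If $V_b$ is indecomposable, the spectrum at $b$ consists of $2$-torsion points. Meromorphic functions on $B$ come from $C$, so the spectrum is constant along the general fibre of $h$ and varies with the fibre.

After shrinking $C^\circ$, we thus have $X_b\cong\bP(\sO\oplus L_c)$ for all $b$ over $c\in C^\circ$, where $L_c\in\Pic^0(E)$ and $L_c^2\not\cong\sO$. The two sections of $X_b$ with normal bundles $L_c^{\pm1}$ sweep out disjoint sections of $X_c\to Y_c$. So
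\[ X_c=\bP(\sO\oplus\sL_c), \]
where $\sL_c$ restricts to $L_c$ on every translate of $E$. Hence $\sL_c$ is a flat line bundle tensored with the pullback of a line bundle of some degree $d$ on $E'$. The number $|d|$ is independent of $c$.

We claim that $d\ne0$. The set of $(c,M)\in C\times\Pic^0(A)$ such that $(\pi_*T_{X/Y})|_{Y_c}\otimes M$ has a non-zero section is analytic. If $d=0$, its general fibre over $C$ is $\{\sO,\sL_c,\sL_c^{-1}\}$. So $\Pic^0(A)$ would contain a compact curve dominating $\Pic^0(E)$, and $A$ would be projective.

\smallskip\emph{Local deformations.}
The sheaf $\fz=g_*T_{X/B}$ consists of commuting vector fields, since $\Aut^0(\bP(\sO\oplus L_c))$ is commutative. By Lemma~\ref{lift}, the cokernel of $\fz\to\sO_B\otimes\ft$ has finite support. For an open set $U\subsetneq C$, coherent sheaves on $h^{-1}(U)$ have no $H^2$. So the map
\[ H^1(h^{-1}(U),\fz)\to H^1(h^{-1}(U),\sO\otimes\ft)=\sO(U)\otimes H^1(E',\sO)\otimes\ft \]
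is surjective.

Let $\xi$ span the line $H^1(E',\sO)\otimes\ft$. The group $G$ acts on this line by the determinant of its action on the Lie algebra of $A$. This determinant is trivial. Otherwise $H^2(A,\R)^G$ would be of type $(1,1)$ and would contain a rational K\"ahler class.

Let $U_0=C^\circ$, and let $U_1$ be a $G$-stable union of small discs around $C\setminus C^\circ$. Lift $\xi$ to invariant classes $\xi_i\in H^1(h^{-1}(U_i),\fz)$. Twisting by $t\xi_i$ gives equivariant families $\sX_i\to U_i\times\C$. Their fibres lie over the tori $A_t$ obtained by twisting $A\to E'$ by $t\xi$.

\smallskip\emph{Gluing.}
Put $U=U_0\cap U_1$. Locally on $U$, we can write $\sX_i=\bP(\sO\oplus\sL_i)$ over the same family of tori $A_t$. The kernel of $\fz\to\sO_B\otimes\ft$ is generated there by the Euler field. So $\sL_1\otimes\sL_0^{-1}$ is fibrewise the pullback of $\exp(t\psi(c))\in\Pic^0(E')$, with $\psi$ holomorphic.

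On the other hand, translation by $x\in A_t$ changes $\sL_0$ by the pullback of the element of $\Pic^0(E')\cong E'$ given by $\pm d$ times the image of $x$. Since $d\ne0$, we can compensate $\exp(t\psi(c))$ by a holomorphic translation $x(c,t)$ with $x(c,0)=0$. Thus, locally on $U$, there are isomorphisms $\sX_0\cong\sX_1$ over $U\times\C$ that are the identity for $t=0$.

As $d\ne0$ and $L_c$ is non-trivial, the vector fields on the fibre over $(c,t)$ are spanned by the Euler field and a lift of $\partial_z$. They form the fibre at $c$ of the rank two bundle $h_*\fz$. By the exponential map, our local isomorphisms therefore form a torsor under the sections of $h_*\fz$ over $U\times\C$ that vanish at $t=0$. Since $U\times\C$ is Stein, a global isomorphism exists. The global isomorphisms form an affine space, on which $G$ has a fixed point.

Gluing by this fixed point, we obtain an equivariant deformation $X_t\to C$ of $X\to C$ whose general fibre is a $\bP^1$-bundle over $A_t$. The torus $A_t$ is projective for a dense set of $t$. For such $t$, the manifold $X_t$ is covered by Moishezon divisors. \qed

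\section{The example: construction and properties}

We now turn to Theorem~\ref{mainB}. Let $\vartheta=\sqrt[3]2$, $\zeta=e^{2\pi i/3}$ and $K=\Q(\vartheta,\zeta)$. Let $\sigma_1,\sigma_2,\sigma_3\colon K\to\C$ send $(\vartheta,\zeta)$ to
\[ (\vartheta,\bar\zeta),\qquad(\zeta\vartheta,\zeta),\qquad(\zeta^2\vartheta,\zeta), \]
respectively. No two of these embeddings are conjugate, so
\[ T=\C^3\big/(\sigma_1,\sigma_2,\sigma_3)\big(\Z[\vartheta,\zeta]\big) \]
is a torus. The group $G=\langle\zeta\rangle$ acts on it, the generator having eigenvalues $(\bar\zeta,\zeta,\zeta)$. Let $\iota$ be the automorphism of $K$ that fixes $\vartheta$ and inverts $\zeta$. Define $G$-invariant alternating forms on $H_1(T,\Q)=K$ by
\[ \ell_1(x,y)=\operatorname{Tr}_{K/\Q}\big(\sqrt{-3}\,x\,\iota(y)\big),\qquad\ell_2(x,y)=\ell_1(\vartheta x,y). \]

\begin{lem}[Properties of $T$]\label{torus}
\leavevmode
\begin{enumerate}
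\item $T$ is simple and not projective.
\item $\ell_1,\ell_2$ are Hodge classes, and $\ell_1^2,\ell_1\ell_2,\ell_2^2$ are linearly independent.
\item Only finitely many linear complex structures on $K\otimes\R$ commute with $G$ and make $\ell_1$ and $\ell_2$ of type $(1,1)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The complex structure is an element $J\in K\otimes\R$. Suppose that $0\ne V\subsetneq K$ defines a subtorus. Then $K'=\{x\in K\mid xV\subset V\}$ is a proper subfield with $J\in K'\otimes\R$. It has no real embedding, so $K'=\Q(\zeta)$. But then $\zeta$ would act on $\C^3$ as a scalar. So $T$ is simple, and $\End(T)\otimes\Q=K$. A polarization would force $K$ to be totally real or CM. This is impossible, as the subfield $\Q(\vartheta)$ is neither.

(2) The embeddings $\sigma_j\iota$ are the conjugates of $\sigma_1,\sigma_2,\sigma_3$ in some order. So the forms $e_j=\sigma_j(\sqrt{-3})\,\sigma_j\wedge\sigma_j\iota$ have type $(1,1)$. With $\vartheta_j=\sigma_j(\vartheta)$, we have $\ell_1=\sum e_j$ and $\ell_2=\sum\vartheta_je_j$. With respect to $e_2e_3,e_1e_3,e_1e_2$, the three products have coordinates $(2)_j$, $(-\vartheta_j)_j$ and $(2\vartheta_j^2)_j$. These are independent by Vandermonde.

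(3) The form $\ell_1$ is non-degenerate, so such a complex structure commutes with $\vartheta$ as well as $\zeta$. It is thus a square root of $-1$ in $K\otimes\R\cong\C^3$.
\end{proof}

\begin{cons}\label{construction}
Let $n\ge5$. Choose $G$-linearized line bundles $L_i$ on $T$ with $c_1(L_i)=3\ell_i$, for instance by tensoring the three $G$-translates of a bundle of class $\ell_i$. Put
\[ Z=\big(\bP(\sO\oplus L_1)\times_T\bP(\sO\oplus L_2)\big)\times\bP^{n-5},\qquad X=Z/G,\qquad Q=T/G, \]
where $G$ acts trivially on $\bP^{n-5}$.
\end{cons}

The space $X$ is uniruled of dimension $n$, and K\"ahler by~\cite{Var89}. Its rational quotient is $Q$.

\begin{prp}[Singularities, topology and contractions]\label{properties}
The space $X$ satisfies \textup{(1)} and \textup{(2)} of Theorem~\ref{mainB}.
\end{prp}

\begin{proof}
The non-trivial elements of $G$ have ages $4/3$ and $5/3$ on $T$, and at least these ages at their fixed points on $Z$. By the Reid--Tai criterion, $X$ is terminal.

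The space $X$ is the quotient of the universal cover of $Z$ by $\pi_1(T)\rtimes G$. Every element outside $\pi_1(T)$ fixes a point of $\C^3$, and then also a point in the fibre over it. These elements generate the group, so $\pi_1(X)=1$ by~\cite{Arm68}.

A bimeromorphic morphism $X\to X'$ to a normal space that is not an isomorphism contracts a curve~\cite[Prop.~6.3]{GS20}. Then $Z\to X'$ contracts an irreducible curve, which lies in a fibre over $T$. Its small deformations map into a Stein open subset of $X'$, so they are contracted too. They cover an open subset of $Z$, because $Z\to T$ is locally trivial with homogeneous fibres. But $Z\to X'$ is generically finite, a contradiction.
\end{proof}

\section{The models of $X$ do not admit algebraic approximations}

\begin{thm}\label{nomodel}
Let $X'$ be a compact K\"ahler space with rational singularities that is bimeromorphic to the space $X$ of Construction~\ref{construction}. Then every sufficiently small deformation of $X'$ maps onto $Q$. In particular, $X'$ is not approximable.
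\end{thm}

A deformation of $X'$ need not lift to a resolution, so the method of~\cite{GS20} does not apply. We recover $\ell_1$ and $\ell_2$ from a coherent sheaf instead.

We work with coherent sheaves on $T$ modulo sheaves of finite support. Since $T$ has no proper subvarieties of positive dimension, line bundles are simple objects of this abelian category. By Hartogs' theorem, non-isomorphic line bundles remain non-isomorphic in it.

\begin{lem}[Persistence of summands]\label{persist}
Let $\sT\to D$ be a deformation of $T$ over a disc and $\sE$ a torsion-free coherent sheaf on $\sT$. Assume that $\sE|_T$ is, modulo finite support, a sum of line bundles with classes in $\Q\ell_1+\Q\ell_2$. Then these classes remain of type $(1,1)$ on $T_t$ for all small $t$.
\end{lem}

\begin{proof}
For very general $t$, the torus $T_t$ is simple and not projective. Indeed, a subtorus or a polarization of a very general fibre would persist on all fibres.

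Allowing finite base changes and shrinking of $D$, choose a filtration of $\sE$ with non-zero torsion-free quotients and of maximal length. Let $\sG$ be one of the quotients, of rank $r$. We claim that for very general $t$, the sheaf $\sG_t$ has no subsheaf of intermediate rank.

Otherwise, for uncountably many $t$, such subsheaves define cycles of degree one over $T_t$ in a relative Grassmannian of $\sG$. The relative cycle space has countably many components, so one of those containing such cycles dominates $D$. After shrinking $D$, the fibres of the Grassmannian carry a continuous family of K\"ahler forms, with classes $\omega_t+\varepsilon c_1(\sO(1))$. Volumes in one component are thus bounded over compact subsets of $D$. By Bishop's theorem the component is proper over $D$; see~\cite{Fuj78}. It therefore contains a curve germ finite over $(D,0)$. After this base change, we get a meromorphic section of the Grassmannian over $\sT$, and so a subsheaf of $\sG$ of intermediate rank. This contradicts maximality.

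By Lemma~\ref{bogomolov}, $\Delta(\sG_t)=0$ for very general $t$. The singular set of $\sG$ meets $T$ in a proper analytic subset, so it is finite over $D$ after shrinking. Removing it does not change cohomology in degrees at most four. Hence $c_1(\sG_t)$ and $c_2(\sG_t)$ are constant, and $\Delta(\sG_0)=0$.

Modulo finite support, $\sG_0$ is a subquotient of $\sE|_T$. So it is a sum of some of the given line bundles, with classes $m_1,\dots,m_r$, and
\[ 0=\Delta(\sG_0)=-\sum_{i<j}(m_i-m_j)^2. \]
By Lemma~\ref{torus}(2), this relation holds in $\operatorname{Sym}^2(\Q\ell_1+\Q\ell_2)$, so all $m_i$ are equal. Thus $m_i=c_1(\sG_t)/r$ is of type $(1,1)$ for all $t$. Every summand of $\sE|_T$ occurs in some $\sG_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{nomodel}]
Let $W$ be a common resolution of $X$ and $X'$. The fibres of $W\to X'$ are connected and Moishezon~\cite[Prop.~6.3]{GS20}, so they map to points of $Q$. We obtain a fibration $f\colon X'\to Q$. Since $X$ and $X'$ have rational singularities, $R^if_*\sO_{X'}=0$ for $i>0$, as this holds for $X\to Q$.

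\medskip\noindent\emph{Step 1: A relatively ample line bundle.}
Take $\gamma\in H^2(X',\Q)$ close to a K\"ahler class. The map $H^2(Q,\R)\to H^2(X',\sO)$ is onto, so $\gamma$ differs from a K\"ahler class by a real class pulled back from $Q$.

The space $H^2(W,\Q)$ is spanned by $H^2(Q,\Q)$ and classes of line bundles. After subtracting a rational class from $Q$, we may thus assume that $\gamma$ maps to zero in $H^2(X',\sO)=H^2(W,\sO)$. Then a positive multiple of $\gamma$ is $c_1(N)$ for a line bundle $N$. Over a contractible Stein open subset of $Q$, this is a K\"ahler class and $H^1(\sO)$ vanishes, so $N$ is positive there. Hence $N$ is $f$-ample. Passing to a power, we assume that it is $f$-very ample and that $R^1f_*N=0$.

\medskip\noindent\emph{Step 2: Its direct image.}
Let $\sN$ be the pullback of $f_*N$ to $T$. Pull $N$ back to a modification of $Z$, push it forward to $Z$ and take the reflexive hull. Modulo finite support, $\sN$ is a subsheaf of the direct image on $T$ of this line bundle. That direct image is a sum of line bundles $L_0\otimes L_1^a\otimes L_2^b$ with $L_0$ fixed. The exponents $(a,b)$ are the weights for the fibrewise action of $(\C^*)^2$ on $Z$.

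Different weights give non-isomorphic simple objects. So $\sN$ is the sum of its intersections with the weight spaces, and is itself a sum of such line bundles. It maps a general fibre of $Z\to T$ birationally onto its image. Hence its weights do not lie on an affine line, for otherwise this map would contract the orbits of a one-parameter subgroup. Therefore $\sEnd(\sN)$ is a sum of line bundles whose classes span $\Q\ell_1+\Q\ell_2$.

\medskip\noindent\emph{Step 3: Deformations.}
Let $\sX'\to S$ be a deformation of $X'$. Pulling back to a resolution, we may assume that $S$ is smooth. By Theorem~\ref{blowdown}, $f$ extends to a morphism $f\colon\sX'\to\sQ$ onto a deformation of $Q$. The singularities of $Q$ are isolated three-dimensional quotient singularities, which are rigid~\cite{Sch71}. So $\sQ$ is locally trivial, the cover $T\to Q$ extends, and $\sQ=\sT/G$ for an equivariant deformation $\sT$ of $T$. By Lemma~\ref{torus}(3), it suffices to show that $\ell_1$ and $\ell_2$ stay of type $(1,1)$. For this we may assume that $S$ is a disc.

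After shrinking $S$, we have $R^if_*\sO_{\sX'}=0$ for $i>0$, and $c_1(N)$ extends to $H^2(\sX',\Z)$. The exponential sequence gives $R^1f_*\sO_{\sX'}^*\cong R^2f_*\Z$. So $N$ extends to line bundles $N_i$ over the members of an open cover of $\sQ$, and these are locally isomorphic over the overlaps. The isomorphisms are unique up to units from $\sQ$. Hence the sheaves $\sEnd(f_*N_i)$ glue to a coherent sheaf on $\sQ$. Let $\sE$ be its pullback to $\sT$, modulo torsion.

Since $R^1f_*N=0$, the sheaves $f_*N_i$ are flat over $S$ and restrict to $f_*N$. Thus $\sE|_T=\sEnd(\sN)$ modulo finite support. By Step~2 and Lemma~\ref{persist}, $\ell_1$ and $\ell_2$ stay of type $(1,1)$. So all nearby fibres of $\sQ$ are isomorphic to $Q$. As $Q$ is not Moishezon, no nearby fibre of $\sX'$ is projective.
\end{proof}

\section{Proof of Theorems~\ref{mainA} and~\ref{mainB}}

We need the following classification; see~\cite[Prop.~1.11]{Lin}.

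\begin{thm}[Threefolds of small algebraic dimension]\label{classification}
A non-uniruled compact K\"ahler threefold $R$ with $a(R)\le1$ is bimeromorphic to one of the following, where $G$ is a finite group.
\begin{enumerate}
\item $T/G$, where $T$ is a three-dimensional torus with $a(T)=0$.
\item $(S\times C)/G$, where $S$ is a surface with $a(S)=0$, $C$ is a curve, and the action is diagonal.
\item A fibration over a curve whose general fibre is an abelian surface.
\item $Y/G$, where $Y\to C$ is an equivariant, locally trivial fibration in non-projective two-dimensional tori over a smooth curve.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Theorem~\ref{mainA}]
By Lemma~\ref{reductions}, we may replace $X$ by any smooth K\"ahler modification. So assume that the rational quotient~\cite{Cam04} is a fibration $X\to R$ of compact K\"ahler manifolds. By~\cite{GHS03}, $R$ is not uniruled. The general fibre is rationally connected, so all holomorphic $2$-forms on $X$ come from $R$. Lemma~\ref{moishezon}, applied to a rational class near a K\"ahler class, shows that $X\to R$ is Moishezon.

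If $\dim R\le2$, we conclude by Theorem~\ref{surface}. So let $\dim X=4$ and $\dim R=3$. The general fibre is then $\bP^1$. If $a(R)=3$, then $X$ is projective.

\medskip\noindent\emph{The case $a(R)=2$.}
We may assume that the algebraic reduction is an elliptic fibration $R\to B_0$ over a projective surface~\cite[Thm.~12.4]{Uen75}, and that its $j$-invariant is a morphism.

Suppose that $j$ is not constant. Locally over a general point, $R$ is $(U\times\C)/(\Z+\tau\Z)$ with $\tau$ holomorphic on $U$. Write a holomorphic $2$-form as $\phi\wedge dz+\psi$, where $\phi$ and $\psi$ involve only differentials from $U$. Invariance under the lattice shows that $\phi$ is independent of $z$ and that
\[ \psi(z+1)=\psi(z),\qquad\psi(z+\tau)+\phi\wedge d\tau=\psi(z). \]
So $\partial_z\psi$ is doubly periodic, hence constant in $z$, hence zero. Thus $\phi\wedge d\tau=0$. All holomorphic $2$-forms on $R$ therefore vanish on the general level surface of $j$ in $R$. A rational class near a K\"ahler class restricts to a K\"ahler class on that surface, which is therefore projective. So $X$ is covered by Moishezon divisors, and Theorem~\ref{curve} applies.

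Suppose that $j$ is constant. Then the monodromy is finite. Base change by the corresponding Galois cover and equivariant resolution give a Galois model $(\wt X,G)$, with an equivariant fibration $\wt X\to B$ over a smooth projective surface. Its general fibre has $b_1=2$, with trivial monodromy. By the invariant cycle theorem, the kernel of $\Alb(\wt X)\to\Alb(B)$ is an elliptic curve. So
\[ Y=B\times_{\Alb(B)}\Alb(\wt X) \]
is a K\"ahler principal elliptic bundle over $B$. The general fibre of the equivariant map $\wt X\to Y$ is a union of copies of $\bP^1$. This map is Moishezon, and after a further modification it is projective. Theorem~\ref{elliptic} applies.

\medskip\noindent\emph{The case $a(R)\le1$.}
We go through Theorem~\ref{classification}. In case (2), $X$ has a Moishezon map onto $S/G$, and Theorem~\ref{surface} applies. In case (3), Theorem~\ref{curve} applies.

In case (1), base change and resolution give a Galois model with a projective fibration onto $T$ whose general fibre is $\bP^1$. If $T$ is simple, use Proposition~\ref{threetorus}. Otherwise, since $a(T)=0$ excludes two-dimensional subtori, $T$ contains a unique elliptic subgroup $E$. Then $a(T/E)=0$, and Theorem~\ref{elliptic} applies to $T\to T/E$.

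In case (4), $Y$ is bimeromorphic to a K\"ahler manifold. So the monodromy preserves a K\"ahler class on the fibre $A$, and it is finite. After an \'etale cover of $C$ and an enlargement of $G$, the map $Y\to C$ is a principal $A$-bundle. By the invariant cycle theorem its Chern class vanishes, so it is flat and $Y$ is K\"ahler. As before, there is a Galois model with a projective fibration onto $Y$ whose general fibre is $\bP^1$. If $a(A)=0$, use Proposition~\ref{twotorus}. If $a(A)=1$, then $A$ has a unique elliptic subgroup $E$, and Theorem~\ref{elliptic} applies to $Y\to Y/E$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainB}]
Take $X$ as in Construction~\ref{construction}. Parts (1) and (2) are Proposition~\ref{properties}, and (4) is Theorem~\ref{nomodel}. The projection
\[ X\to\big(\bP(\sO\oplus L_1)/G\big)\times\bP^{n-5} \]
has relative Picard number one, and $-K_X$ is relatively ample because $Z\to X$ is \'etale in codimension one. So it is a Mori fibration. The first factor of its base is a uniruled K\"ahler fourfold with quotient singularities, which is approximable by Theorem~\ref{mainA}. This proves (3).
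\end{proof}

\end{document}
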